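# The complete Kähler–Ricci flow: existence from a one-sided bound, and unconditional uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be a complete Kähler metric of bounded curvature. We show that a closed current $\omega_0\ge h$ is the initial datum of a complete Kähler–Ricci flow if and only if its Lelong numbers vanish. No upper bound, growth condition or approximating sequence is assumed. We also show that, on any complex manifold, a complete Kähler–Ricci flow is determined by its initial current, with no further hypothesis.

## 1. Introduction

Let $M$ be a connected complex manifold of dimension $n$. A *flow* is a smooth family of Kähler forms, for the given complex structure, with
$$\partial_t\omega=-\operatorname{Ric}(\omega).$$
A flow on $(0,T)$ is *complete* if each $\omega(t)$ is complete. It *starts from* $\omega_0$ if $\omega(t)\to\omega_0$ as currents when $t\to0$. We identify metrics with their $(1,1)$-forms.

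Let $h$ be a complete Kähler metric with bounded curvature, and let $K\ge0$ satisfy
$$R^h(X,\bar X,Y,\bar Y)\le K\big(|X|^2|Y|^2+|\langle X,Y\rangle|^2\big)\tag{1.1}$$
for all $(1,0)$-vectors $X,Y$.

### Previous results

**Existence.** Chau, Li and Tam [CLT] constructed a complete flow on $(0,1/(2nK))$ from any locally uniform limit of bounded-curvature Kähler metrics $\omega_k$ with $h\le\omega_k\le\Lambda h$. The strongest extension I know is due to Chau and Lee [CL, Theorems 1.1 and 1.2], who treat two classes of data.

* Smooth Kähler metrics with $h\le\omega_0\le\Lambda h$, and their locally uniform limits. Here the flow lasts for the bounded-curvature lifespan $T_h$ of $h$.
* $C^2_{\rm loc}$ limits of Kähler metrics with $h\le\omega_k\le\Lambda_kh$. Here the flow lasts for a short time.

Degenerate data that are bounded above are treated in [GLS, HLT, CL]. All these results need an upper bound on the datum or on each member of a global approximating sequence. General rough data are understood on compact manifolds (Guedj–Zeriahi [GZ], Di Nezza–Lu [DL]) and for $n=1$ (Giesen–Topping [GT], Topping–Yin [ToY]).

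**Uniqueness.** Complete Ricci flows are unique under bounded curvature (Chen–Zhu [CZ]) or a $C/t$ curvature bound (Lee [Le]). For $n=1$ they are unique unconditionally [To, ToY].

Huang and Peng [HP1] recently removed all bounds on the *flows* in higher dimensions, also for certain Chern–Ricci flows. They assume that $\omega_0$ is smooth, that $\omega_0\le C\hat\omega$ for a complete $\hat\omega$ with Ricci curvature bounded below, and that $\omega_0-s\operatorname{Ric}(\hat\omega)+\sqrt{-1}\partial\bar\partial u\ge c\,\hat\omega$ for some $c,s>0$ and bounded smooth $u$. Uniqueness then holds up to time $s$. In [HP2] they treat Riemannian flows from complete metrics with lower bounds on Ricci curvature and injectivity radius.

### New results

**Theorem A.** *Let $h$ be a complete Kähler metric with bounded curvature satisfying (1.1), and put $T=1/((n+1)K)\in(0,\infty]$. Let $\omega_0$ be a closed $(1,1)$-current with $\omega_0\ge h$. A complete flow starts from $\omega_0$ if and only if all Lelong numbers of $\omega_0$ vanish. In that case:*

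1. *The flow exists on $(0,T)$, and $\omega(t)\ge(1-(n+1)Kt)\,h$.*
2. *On any open set where $\omega_0$ is continuous, $\omega(t)\to\omega_0$ locally uniformly. On any open set where $\omega_0$ is smooth, the flow is smooth up to $t=0$.*
3. *If also $\omega_0\le\Lambda h$, then for each $T'<T$ we have $\omega(t)\le Ch$ and $|\nabla^l\operatorname{Rm}|^2\le C_l\,t^{-l-2}$ on $M\times(0,T']$.*

In particular, every smooth or continuous Kähler metric $\omega_0\ge h$ starts a complete flow. The constant $n+1$ is optimal as stated, since equality holds for the Fubini–Study metric. In case (3) with $M$ noncompact, applying [CL, Theorem 1.1] at times $t_0\to0$ and using Theorem B extends the flow to $(0,T_h)$.

**Theorem B.** *On any complex manifold, two complete flows on $(0,T)$ that start from the same current are equal.*

The initial datum may be incomplete, degenerate or singular, and there is no reference metric. This extends the uniqueness theorems of Topping and Topping–Yin to Kähler flows in every dimension. It makes no assertion about non-Kähler Ricci flows.

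**Corollary C.** *Suppose $M$ has a complete Kähler metric $h$ with bounded curvature and holomorphic sectional curvature at most $-\kappa<0$. Then every closed positive $(1,1)$-current with zero Lelong numbers starts a unique complete flow on $(0,\infty)$. This flow satisfies $\omega(t)\ge\frac{n+1}{2n}\kappa t\,h$.*

**Example.** The approximation hypothesis of [CL] is a real restriction, even for smooth data. Let $M$ be the product of two punctured discs, with the product $h$ of the complete hyperbolic metrics. Put
$$\omega_0=h+\sqrt{-1}\,\xi\wedge\bar\xi,\qquad \xi=\frac{dz}{z}+\sqrt{-1}\,\frac{dw}{w}.$$
The tori $|z|=|w|=\varepsilon$ are homologous, and their $h$-areas tend to $0$ with $\varepsilon$. So every $h$-bounded closed form has integral $0$ over them, whereas $\omega_0$ has integral $8\pi^2$. Hence $\omega_0$ is not a locally uniform limit of Kähler metrics equivalent to $h$.

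**Method.** For uniqueness we compare the two flows at two independent times. For existence we solve the flow in coordinate balls for a time $\tau$, glue the solutions, and repeat. The key point is that overlapping solutions differ by $O(\tau^2)$, with a constant depending only on a *lower* bound for the metric.

## 2. Notation and quoted results

Write $dd^c=\sqrt{-1}\partial\bar\partial$, $\beta=dd^c|z|^2$ and $B_r=\{|z|<r\}\subset\mathbb C^n$. Along a flow, $\Delta=\operatorname{tr}_{\omega(t)}dd^c$ and $\Box=\partial_t-\Delta$. We abbreviate plurisubharmonic to psh. Locally the flow is the equation
$$\dot v=\log\det(v_{i\bar j}),\qquad \omega=dd^cv>0.\tag{2.1}$$

Besides standard linear theory, we use the following results.

**(F1)** [Sh, TY] Let $h$ be complete Kähler with bounded curvature. There is a smooth proper $\rho\ge1$ with bounded gradient and Hessian. For each $\varepsilon\in(0,1)$ there is a Kähler metric $h_\varepsilon$, with $(1-\varepsilon)h\le h_\varepsilon\le h$, whose curvature and all its covariant derivatives are bounded. We say that such a metric has *bounded geometry*.

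If $h$ has bounded geometry, there are $a\in(0,1)$ and local biholomorphisms $\Phi_x:B_8\to M$, for $x\in M$, with $\Phi_x(0)=x$ and $a\beta\le\Phi_x^*h\le a^{-1}\beta$. Each derivative of $\Phi_x^*h$ is bounded uniformly in $x$.

**(F2)** [Pe, Lemma 8.3(a)] Along a complete flow, $\Box\, d_t(p,\cdot)\ge-C$ outside $B_t(p,\frac12)$, in the sense of smooth upper barriers. Here $C$ depends only on $n$ and an upper Ricci bound on that ball. Distance is normalized so that $\Delta$ is the Laplace–Beltrami operator.

**(F3)** [Ch, Corollary 2.3] A complete flow on $(0,T)$ has $\operatorname{tr}_\omega\operatorname{Ric}(\omega)\ge-n/t$. In (2.1) this reads $\ddot v\le n/t$.

The last inequality gives $\dot v(\sigma)\ge\dot v(t)+n\log(\sigma/t)$ for $\sigma<t$. Integrating, with $v(0)=\lim_{t\to0}v(t)$, we get
$$t\dot v(t)\le v(t)-v(0)+nt.\tag{2.2}$$

**(F4)** [Ca] On a compact complex torus, every Kähler metric starts a smooth flow on $[0,\infty)$.

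**(F5)** (Evans–Krylov theory.) Continuous viscosity solutions of $\dot v=\mathcal F(D^2v)$, with $\mathcal F$ concave and uniformly elliptic, are locally in the parabolic class $C^{2,\alpha}$ [Wa]. If a flow on $B_r\times(t_0-r^2,t_0]$ satisfies $\Lambda^{-1}\beta\le\omega\le\Lambda\beta$, then $|D^l\omega|(0,t_0)\le C(n,l,\Lambda)r^{-l}$ [SW].

**(F6)** If $u$ is psh with zero Lelong numbers, then $e^{-pu}\in L^1_{\rm loc}$ for all $p>0$ [Sk]. If $f>0$ is smooth on a closed ball $\bar B$, there is a smooth strictly psh $\psi$ with $\det(\psi_{i\bar j})=f$ and $\psi|_{\partial B}=0$ [CKNS]. It satisfies $-C_B\|f\|_{L^2}^{1/n}\le\psi\le0$ [CP].

**(F7)** [Ro, ST] If $h$ is Kähler with holomorphic sectional curvature at most $-\kappa\le0$, then along any flow $\Box\log\operatorname{tr}_\omega h\le-\frac{n+1}{2n}\kappa\operatorname{tr}_\omega h$.

## 3. Uniqueness

**Lemma 3.1.** *For a complete flow on a compact interval $I$, there are a continuous proper function $\ell:M\times I\to[0,\infty)$ and a constant $C_*\ge0$ with the following property. Near each point there is a smooth $\tilde\ell\ge\ell$ such that, at that point, $\tilde\ell=\ell$, $|\partial\tilde\ell|^2\le1$ and $\Box\tilde\ell\ge-C_*$.*

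*Proof.* Fix $p\in M$. For $t$ near $t_0$, the metrics $\omega(t)$ and $\omega(t_0)$ are close on the compact set $\bar B_{t_0}(p,L+1)$. Hence $B_t(p,L)$ lies in this set. It follows that $d_t(p,x)$ is continuous and proper on $M\times I$. In particular, the Ricci curvature is uniformly bounded on the balls $B_t(p,\frac12)$.

Take $\ell=\chi(d_t(p,\cdot))$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$, $0\le\chi'\le1$, and $\chi'=1$ on $[2,\infty)$. The claim follows from (F2). ∎

**Lemma 3.2.** *Let a complete flow start from $\omega_0$. Pull it back to a ball $U$ by a local biholomorphism, and write $\omega_0=dd^cu_0$ there with $u_0$ psh. Then there is a smooth solution $u$ of (2.1) on $U\times(0,T)$ with $dd^cu=\omega$ and $u(t)\to u_0$ pointwise and in $L^1_{\rm loc}$. Extended by $u_0$, it is upper semicontinuous on $U\times[0,T)$.*

*Proof.* Choose a potential $u(t_1)$ of $\omega(t_1)$, and define $u$ by integrating $\dot u=\log(\omega^n/\beta^n)$ in time. By (F3), on each compact subset $\dot u\ge n\log t-C$ for $t\le t_1$. Thus
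$$u(t)-\int_0^t(n\log\sigma-C)\,d\sigma$$
decreases as $t\downarrow0$. Its limit is psh or identically $-\infty$.

The second case is impossible, because $\dot u\le\operatorname{tr}_\beta\omega(t)$ and the local masses of $\omega(t)$ stay bounded as $t\to0$. So the limit is a psh potential of $\omega_0$. Adding a pluriharmonic function makes it $u_0$. The monotone convergence gives the remaining claims. ∎

**Proof of Theorem B.** Let $\omega,\tilde\omega$ be the two flows. Let $u,w$ be their respective local potentials from Lemma 3.2, with the same $u_0$. The operator $\Box$ refers to $\omega(t)$.

The function $f=w-u$ is globally defined, since it is the $L^1_{\rm loc}$ limit of $\int_\varepsilon^t\log(\tilde\omega^n/\omega^n)$ as $\varepsilon\to0$. For $s\ge0$ and $t>0$ put
$$Q(x,s,t)=w(x,s)-u(x,t)-(s-t)\,\dot u(x,t).$$
The combination $u+(s-t)\dot u$ with $s$ fixed is familiar from Tian–Zhang [TZ]. Here $s$ will be a variable in the maximum principle.

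The function $Q$ is globally defined, because for $s>0$
$$Q=f(s)+\int_t^s\log\frac{\omega(\sigma)^n}{\omega(t)^n}\,d\sigma.$$
It is upper semicontinuous, and smooth for $s>0$. By (2.2),
$$Q(x,0,t)\le nt.\tag{3.1}$$
Since $\ddot u=\Delta\dot u$, we have
$$\partial_sQ=\log\frac{\tilde\omega(s)^n}{\omega(t)^n},\qquad \Box Q=n-\operatorname{tr}_{\omega(t)}\tilde\omega(s).$$
The arithmetic–geometric mean inequality therefore gives
$$\Box(Q-nt)\le-n\,e^{\partial_sQ/n}.\tag{3.2}$$

*Step 1: $f(t)\le nt$.* Fix $0<\varepsilon<S<T$ and $L>0$, and take $\ell$ from Lemma 3.1 for $\omega$ on $[\varepsilon,S]$. On $D=\{(x,t):\ell<L,\ \varepsilon<t\le S\}$ define
$$W_1=\frac S{t-\varepsilon},\qquad W_2=\frac{S(2C_*L+6)}{(L-\ell)^2},\qquad W=W_1+W_2,\qquad G=n\log W>0.$$
We compute derivatives at a point with $\tilde\ell$ in place of $\ell$. Then $\Box W_i\ge-W_i^2/S$ for $i=1,2$, so
$$\Box G\ge n\,\frac{\Box W}{W}>-\frac{nW}S.\tag{3.3}$$

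Suppose $Q-nt-sG$ has a positive supremum over $(x,t)\in D$ and $s\in[0,S]$. The function $Q$ is bounded above there. By (3.1) and upper semicontinuity, $s$ stays away from $0$ along a maximizing sequence. So $G$ stays bounded along that sequence, and the supremum is attained at a point with $(x,t)\in D$ and $s>0$. This point is still a local maximum after $\ell$ is replaced by $\tilde\ell$.

At this point $\partial_sQ\ge G$, also if $s=S$. By (3.2) and (3.3),
$$0\le\Box(Q-nt-sG)<-nW+\frac sS\,nW\le0,$$
a contradiction. Hence $Q\le nt+sG$. Put $s=t=S$, let $L\to\infty$, and then let $\varepsilon\to0$. At a fixed $x$ we have $G\to0$, so $f(x,S)\le nS$.

*Step 2: $f\le0$.* With this bound we conclude by the linear maximum principle, as in [HP1]. We have
$$\Box f=\log\frac{\tilde\omega^n}{\omega^n}-\operatorname{tr}_\omega\tilde\omega+n\le0.$$
For $\eta>0$, Step 1 shows that $f-\eta(\ell+(C_*+1)t)$ attains its maximum on $M\times[\varepsilon,S]$. By Lemma 3.1 the maximum cannot occur at $t>\varepsilon$. Letting $\eta\to0$ gives $f(S)\le\sup_Mf(\varepsilon)\le n\varepsilon$.

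Thus $f\le0$. By symmetry $f=0$, so $\omega=\tilde\omega$. ∎

## 4. Comparison and compactness

A *classical* solution, subsolution or supersolution of (2.1) on a time interval $[0,b]$ is continuous, smooth for $t>0$ with $dd^cv>0$, and satisfies (2.1) with $=$, $\le$ or $\ge$ respectively.

More generally, an upper semicontinuous function $w$ is a *subsolution* if each $(z,t)$ with $t>0$ has a backward neighbourhood $V\times(t-\eta,t]$ carrying a smooth subsolution $\psi\le w$ with $\psi(z,t)=w(z,t)$. We call $\psi$ a *support function*. *Supersolutions* are lower semicontinuous and have smooth supersolutions $\psi\ge w$ as support functions.

**Lemma 4.1 (local comparison).** *Let $w$ be a subsolution and $v$ a classical supersolution on $\bar B_r\times[0,b]$, with $w\le v$ at $t=0$. For $a>0$ there is $C=C(n,a,r)$ such that:*

1. *If $dd^cv\ge at\beta$, then $w\le v+Ct$ on $\bar B_{3r/4}$.*
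2. *If $b\le1$ and $dd^cv\ge a\beta$, then $w\le v+Ct^2$ at $z=0$.*

No boundary condition and no upper bound on $dd^cv$ is assumed.

*Proof.* (1) Let $\zeta=-2n\log(1-|z|^2/r^2)\ge0$. Then $dd^c\zeta\le2nr^{-2}e^{\zeta/n}\beta$.

Suppose $w-v-t(\zeta+C)$ has a positive supremum. By upper semicontinuity, $t$ stays away from $0$ along a maximizing sequence. Hence the supremum is attained with $t>0$ and $|z|<r$. A support function $\psi$ of $w$ at that point satisfies $dd^c\psi\le dd^cv+t\,dd^c\zeta$ there. So
$$\zeta+C\le\dot\psi-\dot v\le n\log\Big(1+\frac{2n}{ar^2}e^{\zeta/n}\Big)\le\zeta+n\log\Big(1+\frac{2n}{ar^2}\Big).$$
This is false for large $C$.

(2) Let $\Delta_v$ be the Laplacian of $dd^cv$. By concavity of $\log\det$, support functions satisfy $(\partial_t-\Delta_v)(\psi-v)\le0$. With $C$ from (1), the function $2Cr^{-2}t|z|^2+C't^2$ dominates $w-v$ on the parabolic boundary of $B_{3r/4}\times[0,b]$. Since $\Delta_v|z|^2\le n/a$, it is a strict supersolution of $\partial_t-\Delta_v$ for $t>0$ if $C'>Cn/(ar^2)$. The maximum principle gives the claim. ∎

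**Lemma 4.2 (Schwarz lemma).** *Let $\omega(t)$ be a smooth flow on $[0,b]$, and let $h$ be a Hermitian metric whose Chern curvature satisfies (1.1). Assume either that the manifold is compact, or that $h$ is complete Kähler with bounded curvature and $\omega(t)\ge c'h$ on $[0,b]$ for some $c'>0$. If $\omega(0)\ge ch$ with $c>0$, then*
$$\omega(t)\ge(c-(n+1)Kt)\,h.$$
*If moreover $h$ is as in (F7), then $\omega(t)\ge\big(\frac cn+\frac{n+1}{2n}\kappa t\big)h$.*

*Proof.* Let $\mu=\max_\xi|\xi|^2_\omega/|\xi|_h^2$, taken over nonzero $(1,0)$-covectors. This is the largest eigenvalue of $h$ relative to $\omega$. At a given point, extend a maximizing $\xi$ to a local, time-independent holomorphic form with $\nabla^h\xi=0$ at that point.

The Bochner formula $\Box|\xi|^2_\omega=-|\nabla\xi|^2_\omega$ and Cauchy–Schwarz give $\Box\log|\xi|^2_\omega\le0$. Let $Y$ be the $h$-unit vector dual to $\xi$, and let $(e_k)$ be an $\omega$-unitary frame. Then
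$$\Delta\log|\xi|_h^2=\sum_kR^h(e_k,\bar e_k,Y,\bar Y)\le K(n\mu+\mu).$$
Thus $\Box\log\mu\le(n+1)K\mu$ in the sense of lower barriers. Comparison with the corresponding ODE gives the first claim.

In the noncompact case $\mu$ and $|\Delta\rho|$ are bounded. The comparison is then justified by adding $\eta e^{Lt}\rho$ to the ODE solution, with $L$ large, and letting $\eta\to0$. The second claim follows in the same way from (F7). ∎

**Lemma 4.3 (compactness).** *Let $u_0$ be psh with zero Lelong numbers on $U\subset\mathbb C^n$. Let $v_i$ be classical solutions on $U\times[0,b]$, with $v_i(0)$ smooth. Assume that for some constants $a>0$ and $A$,*
$$dd^cv_i\ge at\beta,\qquad \ddot v_i\le n/t,\qquad v_i(0)\ge u_0-A,\qquad v_i(0)\to u_0\ \text{in }L^1_{\rm loc}.$$
*Then a subsequence converges in $C^\infty_{\rm loc}(U\times(0,b])$ to a solution $v$. Moreover $v\ge u_0-A-C(n,a,b)$, and $v(t)\to u_0$ in $L^1_{\rm loc}$ as $t\to0$.*

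*Proof.* The psh functions $v_i(0)$ are locally uniformly bounded above. Comparing with the stationary solutions $|z|^2+\text{const}$ in Lemma 4.1(1), we see that the $v_i$ are too.

For a lower bound we localize a subsolution from [GZ]. Fix $s\in(0,b]$ and a ball $B\Subset U$. By (F6) there are strictly psh $\psi_i$ on $B$ with
$$\det\big((\psi_i)_{k\bar l}\big)=e^{-v_i(0)/s},\qquad -C(s)\le\psi_i\le0.$$
For $0\le t\le s$ put
$$w=(1-t/s)\,v_i(0)+(t/s)\,\psi_i+n\big(t\log(t/s)-t\big).$$
Then $\dot w\le-v_i(0)/s+n\log(t/s)\le\log\det(w_{k\bar l})$. Lemma 4.1(1) gives $v_i(s)\ge-C'(s)$ on a smaller ball. Since $\dot v_i\ge n\log(at)$, the $v_i$ are locally uniformly bounded on $U\times(0,b]$.

Next, $\ddot v_i\le n/t$ gives
$$\dot v_i(t)\le\tfrac2t\big(v_i(t)-v_i(t/2)\big)+n\log2.$$
So the determinant of $dd^cv_i$ is locally uniformly bounded above. Together with $dd^cv_i\ge at\beta$, this bounds $dd^cv_i$ from both sides. By (F5), a subsequence converges smoothly.

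Finally,
$$n\log(at)\le\dot v_i\le\operatorname{tr}_\beta dd^cv_i.$$
The left inequality gives $v_i\ge u_0-A-C$. Thus $v_i(t)$ is bounded in $L^1_{\rm loc}$, and the local masses of $dd^cv_i(t)$ are bounded uniformly in $i$ and $t$. The two inequalities now give $\|v_i(t)-v_i(0)\|_{L^1(E)}\le C_E\,t(1+|\log t|)$ for compact $E$. This proves the last claim. ∎

## 5. Local flows and gluing

In Sections 5–7, $h$ has bounded geometry. From the charts in (F1), choose a family $\Phi_j$ such that the sets $\Phi_j(B_1)$ cover $M$ and the sets $\Phi_j(B_8)$ are locally finite. This is possible because the latter have uniformly bounded diameter. Put $h_j=\Phi_j^*h$ and $r_0=a/4$.

Suppose $z,z'\in B_3$ and $\Phi_j(z)=\Phi_l(z')$, where $j=l$ is allowed. Lifting radial segments gives a holomorphic *transition map*
$$F:B(z,2r_0)\to B(z',1),\qquad F(z)=z',\qquad\Phi_l\circ F=\Phi_j.$$

For a smooth closed real $(1,1)$-form $\alpha$, put $\alpha_t=\alpha-t\operatorname{Ric}(h)$ and consider
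$$\dot\varphi=\log\frac{\omega_\varphi^n}{h^n},\qquad\omega_\varphi=\alpha_t+dd^c\varphi>0.\tag{5.1}$$
We use this equation on $M$ and, by pullback, in the charts. Choose $q_j$ with $dd^cq_j=\Phi_j^*\alpha$, and put $p_j=q_j+t\log\det h_j$. The substitution $v=p_j+\varphi$ turns (5.1) into (2.1), and defines sub- and supersolutions of (5.1).

Let $\varphi_j,\varphi_l$ solve (5.1) on $B_5\times[t_0,t_0+b]$ in the charts $j$ and $l$. Assume $b\le1$ and that both forms are at least $h/2$. For $z,z',F$ as above, Lemma 4.1(2) gives
$$\varphi_j(z,t)-\varphi_l(z',t)\le\sup_{\bar B(z,r_0)}(\varphi_j-\varphi_l\circ F)(\cdot,t_0)+C_1(t-t_0)^2,\tag{5.2}$$
where $C_1=C_1(n,a)$.

We will use the regularized maximum [De, §I.5]
$$\mathcal M_\delta(y_1,\dots,y_m)=\int\max_i(y_i+\delta\xi_i)\prod_i\theta(\xi_i)\,d\xi,$$
where $\theta$ is a smooth even probability density supported in $[-\frac12,\frac12]$. It has the following properties.

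* It is smooth, symmetric, convex and nondecreasing, and it commutes with adding a constant to all entries.
* It lies between $\max y_i$ and $\max y_i+\delta/2$.
* Its second derivatives are bounded by $C_m/\delta$.
* An entry that is at least $\delta$ below another entry may be deleted.

**Lemma 5.1.** *There is $C_0\ge1$, depending only on the bounds in (F1), with the following property. If $u\in C^\infty(B_7)$ and $dd^cu\ge ch_j$ with $0<c\le1$, then (2.1) has a smooth solution $v$ on $B_5\times[0,\infty)$ with*
$$v(0)=u,\qquad dd^cv\ge(c-C_0t)h_j,\qquad\ddot v\le n/t.$$

*Proof.* For large $L\ge1/a$, the function $\tilde u=\mathcal M_1(u,L(|z|^2-30))$ equals $u$ on $B_5$ and equals $L(|z|^2-30)$ near $|z|=6$. Extend it by the latter formula outside $B_6$.

Fix a cutoff $0\le\chi\le1$ supported in $B_6$ and equal to $1$ on $B_5$. Put $\tilde h=\chi h_j+(1-\chi)a\beta$. Since $\tilde h\le h_j$ on $B_6$, we have $dd^c\tilde u\ge c\tilde h$ on $\mathbb C^n$.

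Both forms are constant outside $B_6$, so they define metrics on the torus $\mathbb C^n/(20\mathbb Z)^{2n}$. The Chern curvature of $\tilde h$ is bounded independently of $j$, $u$ and $c$. Run the flow $\omega(t)$ from $dd^c\tilde u$ on this torus by (F4). On $B_5$ put $v=u+\int_0^t\log(\omega^n/\beta^n)$. Lemma 4.2 and (F3) give the two estimates. ∎

The next lemma is a quantitative form of Richberg's gluing argument.

**Lemma 5.2.** *Let $\gamma$ be a smooth real $(1,1)$-form on $M$, and let $c>0$ and $0<\delta\le1$. Suppose $f_j\in C^\infty(B_3)$ satisfy $\Phi_j^*\gamma+dd^cf_j\ge ch_j$, and that $|f_j(z)-f_l(z')|\le\delta$ whenever $\Phi_j(z)=\Phi_l(z')$. Then there is $f\in C^\infty(M)$ with*
$$|f\circ\Phi_j-f_j|\le3\delta\ \text{ on }B_3,\qquad\gamma+dd^cf\ge(c-\delta/a)h.$$
*Suppose also that $E$ is compact and that $\Phi_j^*\gamma+dd^cf_j\le\Lambda h_j$ for all $j$ with $\Phi_j(B_3)\cap E\ne\emptyset$. Then $\gamma+dd^cf\le C(E,\Lambda)h$ on $E$, with a constant independent of $\delta$ and $\gamma$.*

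*Proof.* Define
$$f(x)=\mathcal M_\delta\big(f_j(z)-\delta|z|^2\ :\ z\in\bar B_2,\ \Phi_j(z)=x\big).$$
The number of entries is locally bounded in $x$. Some entry has $|z|<1$, and every entry with $|z|^2\ge3$ is at least $\delta$ below it. So $f$ is locally $\mathcal M_\delta(y_1,\dots,y_m)$ for a fixed list of smooth functions $y_i$, obtained from local inverses of the charts. This gives smoothness and the first estimate.

Write $\mathcal M_i$ and $\mathcal M_{ik}$ for the derivatives of $\mathcal M_\delta$. Since $\sum_i\mathcal M_i=1$ and $\sum_k\mathcal M_{ik}=0$,
$$\gamma+dd^cf=\sum_i\mathcal M_i\,(\gamma+dd^cy_i)+\sum_{i,k}\mathcal M_{ik}\sqrt{-1}\,\partial(y_i-y_1)\wedge\bar\partial(y_k-y_1).$$
The last sum is nonnegative, which gives the lower bound.

For the upper bound, let $z,z'\in\bar B_2$ lie over the same point of $E$, and put $g=f_j-f_l\circ F$ on $B(z,r_0)$. Then $|g|\le\delta$ and $|\operatorname{tr}_\beta dd^cg|\le C\Lambda$. The gradient estimate for Poisson's equation on $B(z,r_0\sqrt\delta)$ gives $|Dg(z)|\le C(1+\Lambda)\sqrt\delta$. Hence $|\partial(y_i-y_1)|_h^2\le C(\Lambda)\delta$, and the last sum is bounded on $E$ independently of $\delta$. ∎

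## 6. Existence for smooth data

Put $T_0=1/(4C_0)$.

**Proposition 6.1.** *Let $\omega_0\ge ch$ be a smooth Kähler form, with $\frac78\le c\le1$. Then (5.1) with $\alpha=\omega_0$ has a classical solution on $M\times[0,T_0)$ with $\varphi(0)=0$ and $\omega_\varphi\ge(c-C_0t)h$.*

*Proof.* For large $N$ put
$$\tau=T_0/N,\qquad t_k=k\tau,\qquad\delta=C_1\tau^2,\qquad c_k=c-C_0t_k-k\delta/a.$$
Since $N\delta=O(\tau)$, we may assume that $c_k\ge\frac12$ for $k\le N$ and that $\delta\le a/4$. Constants below are independent of $k$ and $N$. A subscript $E$ or $j$ indicates dependence on a compact set or a chart.

*Step 1: the scheme.* Set $\varphi^0=0$. Suppose $\varphi^k\in C^\infty(M)$ satisfies $\alpha_{t_k}+dd^c\varphi^k\ge c_kh$. Lemma 5.1 gives solutions $\varphi^k_j$ of (5.1) on $B_5\times[t_k,t_{k+1}]$ with initial value $\varphi^k\circ\Phi_j$. They and their forms $\omega_j^k$ satisfy
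$$\omega_j^k\ge(c_k-C_0\tau)h_j\ge\tfrac12h_j,\qquad\ddot\varphi_j^k\le\frac n{t-t_k}.\tag{6.1}$$
By (5.2), $|\varphi_j^k(z,t)-\varphi_l^k(z',t)|\le\delta$ whenever $z,z'\in B_3$ lie over the same point. Glue the functions $\varphi_j^k(t_{k+1})$ by Lemma 5.2, and call the result $\varphi^{k+1}$. Then $\alpha_{t_{k+1}}+dd^c\varphi^{k+1}\ge c_{k+1}h$, so the construction continues up to $k=N$.

*Step 2: a global subsolution and supersolution.* Let $A=5+4n/a$. For $t\in(t_k,t_{k+1}]$, and with $k=0$ at $t=0$, define
$$\varphi^+(x,t)=\min\{\varphi_j^k(z,t)+\delta|z|^2\}+A\delta(k+t),$$
$$\varphi^-(x,t)=\max\{\varphi_j^k(z,t)-\delta|z|^2\}-A\delta(k+t).$$
The extrema are taken over pairs $(j,z)$ with $z\in\bar B_2$ and $\Phi_j(z)=x$. They are attained only where $|z|^2<2$. So on each time step, $\varphi^\pm$ is locally the minimum or maximum of finitely many smooth functions.

Since $\delta\beta\le(2\delta/a)\omega_j^k$, adding $\pm\delta|z|^2$ changes the right side of (5.1) by at most $4n\delta/a\le A\delta$. The smooth functions defining $\varphi^+$ are therefore supersolutions, and those defining $\varphi^-$ are subsolutions. Their forms lie between $\frac12\omega_j^k$ and $2\omega_j^k$.

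Since $A\ge5$, the first estimate in Lemma 5.2 shows that $\varphi^+$ jumps up and $\varphi^-$ jumps down just after each $t_k$ with $k\ge1$. This gives the required semicontinuity. Hence $\varphi^+$ is a supersolution and $\varphi^-$ is a subsolution on $M\times[0,T_0]$. Also $\varphi^-(0)\le0\le\varphi^+(0)$, and
$$|\varphi^\pm\circ\Phi_j-\varphi_j^k|\le C\tau\quad\text{on }B_3\times[t_k,t_{k+1}].\tag{6.2}$$

*Step 3: the time increments.* On a coordinate ball, let $u_0$ be a potential of $\omega_0$. Then $u_0+Lt$ is a supersolution of (2.1) for large $L$. Lemma 4.1(1) gives
$$\varphi^-\le C_Et\quad\text{on each compact }E.\tag{6.3}$$

We next use a scaling argument in the style of Bénilan and Crandall. We claim that for $1<\lambda\le2$,
$$\varphi^-(t)\le\lambda\varphi^+(t/\lambda)+nt\log\lambda.\tag{6.4}$$
For $L>1$, put $\zeta=-2n\log(1-\rho/L)$ on $\{\rho<L\}$. Then $\zeta\ge0$ and $dd^c\zeta\le CL^{-1}e^{\zeta/n}h$. Fix $\eta>0$, and suppose that
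$$\varphi^-(t)-\lambda\varphi^+(t/\lambda)-nt\log\lambda-t(\zeta+\eta)$$
has a positive supremum. As in Lemma 4.1, the supremum is attained at some $(x,t)$ with $t>0$ and $\rho(x)<L$.

Let $\omega^-$ and $\omega^+$ be the forms of the support functions from Step 2 at $(x,t)$ and $(x,t/\lambda)$ respectively. We have $\alpha_t\le\lambda\alpha_{t/\lambda}$ and $\omega^+\ge h/4$. The spatial maximum condition therefore gives
$$\omega^-\le\lambda\omega^++t\,dd^c\zeta\le\big(1+4CL^{-1}e^{\zeta/n}\big)\lambda\omega^+.$$
The time derivative then gives
$$\zeta+\eta\le\log\frac{(\omega^-)^n}{(\lambda\omega^+)^n}\le\zeta+n\log(1+4C/L).$$
This is false for large $L$. Letting $L\to\infty$ and then $\eta\to0$ proves (6.4).

For $k\ge1$, take $t=t_{k+1}$ and $\lambda=1+1/k$. By (6.2),
$$\varphi^{k+1}\le(1+1/k)\varphi^k+C\tau.$$
By (6.2) and (6.3), $\varphi^k\le C_Ek\tau$ on $E$. In the other direction, $\dot\varphi_j^k\ge-n\log2$. Together these give, for all $k\ge0$,
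$$|\varphi^{k+1}-\varphi^k|\le C_E\tau\quad\text{on }E.\tag{6.5}$$

*Step 4: local upper bounds for the forms.* By (6.1) and (2.2),
$$\dot\varphi_j^k(t)\le\frac{\varphi_j^k(t)-\varphi^k\circ\Phi_j}{t-t_k}+n.\tag{6.6}$$
At $t=t_{k+1}$ the right side is at most $C_j$ on $B_3$, by (6.5) and Lemma 5.2. This bounds the determinant of $\omega_j^k(t_{k+1})$. With (6.1), we get $\omega_j^k(t_{k+1})\le C_jh_j$ on $B_3$. The last part of Lemma 5.2 now yields
$$\tfrac12h\le\alpha_{t_k}+dd^c\varphi^k\le C_Eh\quad\text{on every compact }E,\text{ for all }k.\tag{6.7}$$
This bound is not obtained by induction on $k$, so the constants do not accumulate.

Let $u=p_j(t_k)+\varphi^k\circ\Phi_j$. By (6.7), $u+C_j(t-t_k)$ is a supersolution of (2.1) on $\bar B_4$. Lemma 4.1(1) then bounds the right side of (6.6) on $B_3$ throughout the time step. Therefore
$$\tfrac12h_j\le\omega_j^k\le C_jh_j\quad\text{on }B_3\times[t_k,t_{k+1}].\tag{6.8}$$

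*Step 5: the limit.* By (6.5) and (6.7), the $\varphi^k$ and their Laplacians are locally uniformly bounded. Their piecewise linear interpolants in time are thus locally equi-Lipschitz. Along a subsequence $N\to\infty$, they converge locally uniformly on $M\times[0,T_0]$ to a function $\varphi$ with $\varphi(0)=0$. By (6.2) and (6.8), $\varphi^\pm\to\varphi$ locally uniformly as well. As currents,
$$(c-C_0t)h\le\alpha_t+dd^c\varphi\le C_Eh.\tag{6.9}$$

Work on a relatively compact coordinate ball, and pass to the potentials $v^\pm$ and $v$ of (2.1). By (6.8) and (6.9), there is $\Lambda$ such that the complex Hessians of $v$ and of all the support functions from Step 2 lie between $\Lambda^{-1}I$ and $\Lambda I$. Define
$$\mathcal F(D^2v)=\min\big\{\operatorname{tr}\big(P\,(v_{i\bar j})\big)-\log\det P-n\ :\ P\text{ Hermitian},\ \Lambda^{-1}I\le P\le\Lambda I\big\}.$$
This operator is concave and uniformly elliptic on real symmetric matrices. It equals $\log\det(v_{i\bar j})$ when $\Lambda^{-1}I\le(v_{i\bar j})\le\Lambda I$.

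A test function touching $v^+$ from below also touches its support function from below. So $v^+$ is a viscosity supersolution of $\dot v=\mathcal F(D^2v)$. Likewise $v^-$ is a viscosity subsolution. By stability, their common limit $v$ is a viscosity solution.

By (F5), $v$ is $C^{2,\alpha}$ for $0<t<T_0$. By (6.9) it solves (2.1). Schauder theory then shows that it is smooth. ∎

## 7. Existence for currents

**Proposition 7.1.** *If $\omega_0\ge h$ is a closed current with zero Lelong numbers, then a flow on $(0,T_0)$ starts from $\omega_0$ and satisfies $\omega(t)\ge(1-C_0t)h$.*

*Proof.* Patching local potentials by a partition of unity, write $\omega_0=\alpha+dd^c\varphi_0$ with $\alpha$ smooth and closed. Then $u_j=q_j+\varphi_0\circ\Phi_j$ is psh on $B_8$. We first construct global smooth approximations of $\varphi_0$.

Let $u_{j,i}$ be the standard mollification of $u_j$ at scale $1/i$. On $B_7$ we have $u_{j,i}\downarrow u_j$ and $dd^cu_{j,i}\ge(1-C/i)h_j$. For large $i$, Lemma 5.1 gives solutions $\varphi_{j,i}$ of (5.1) on $B_5\times[0,T_0]$ with initial values $u_{j,i}-q_j$ and forms at least $h_j/2$.

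By Lemma 4.3, along a diagonal subsequence they converge for $t>0$ to smooth solutions $\varphi_j$. These satisfy
$$\omega_{\varphi_j}\ge(1-C_0t)h_j,\qquad\varphi_j\ge\varphi_0\circ\Phi_j-C,\qquad\varphi_j(t)\to\varphi_0\circ\Phi_j\ \text{in }L^1_{\rm loc}.$$

Let $z,z'\in B_3$ lie over the same point, with transition map $F$, and fix $m$. As $i\to\infty$, the continuous functions $\big(\varphi_{j,i}(0)-\varphi_{l,m}(0)\circ F\big)^+$ decrease to $0$. By Dini's theorem they converge uniformly on $\bar B(z,r_0)$. Apply (5.2), let $i\to\infty$, and then let $m\to\infty$. By symmetry,
$$|\varphi_j(z,t)-\varphi_l(z',t)|\le C_1t^2.$$

For small $\tau$, glue the functions $\varphi_j(\tau)$ by Lemma 5.2 to obtain $f_\tau\in C^\infty(M)$. Since $\operatorname{Ric}(h)$ is bounded,
$$\alpha+dd^cf_\tau\ge(1-C\tau)h,\qquad f_\tau\ge\varphi_0-C,\qquad f_\tau\to\varphi_0\ \text{in }L^1_{\rm loc}.$$

Proposition 6.1 gives a flow from $\alpha+dd^cf_\tau$ that is bounded below by $(1-C\tau-C_0t)h$. This flow is complete, so (F3) applies to it. Now let $\tau\to0$ and apply Lemma 4.3 on a countable cover by relatively compact coordinate balls. A diagonal subsequence converges to the required flow. ∎

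## 8. Proofs of Theorem A and Corollary C

We return to a metric $h$ that is only assumed to have bounded curvature.

**Necessity of zero Lelong numbers.** Let a complete flow start from $\omega_0$, with local potential $u$ as in Lemma 3.2. If the Lelong number at the origin is positive, then $u_0\le\nu\log|z|^2+A$ on some $\bar B_r$, with $\nu>0$. For $0<\varepsilon<1$ and $0\le t\le\nu/(2n)$, put
$$v=(\nu-nt)\log(|z|^2+\varepsilon)+|z|^2+A+nt\log(\nu+r^2+1).$$
Then
$$\beta\le dd^cv\le\frac{\nu+r^2+1}{|z|^2+\varepsilon}\,\beta,$$
so $v$ is a supersolution. Lemma 4.1(1) gives $u\le(\nu-nt)\log\varepsilon+C$ at $z=0$, with $C$ independent of $\varepsilon$. Letting $\varepsilon\to0$ contradicts the smoothness of $u$ for small $t>0$.

**Existence and part (1).** Proposition 7.1, applied with the metric $h_\varepsilon$ of (F1), gives a short-time flow from $\omega_0$ with $\omega(t)\ge(1-C_\varepsilon t)(1-\varepsilon)h$.

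Let $T^*$ be the supremum of those $b<T$ for which some flow on $(0,b]$ starts from $\omega_0$ and dominates a fixed positive multiple of $h$. Then $T^*>0$. By Theorem B, all these flows are restrictions of a single flow on $(0,T^*)$.

For every $\varepsilon$, this flow satisfies $\omega(t_0)\ge(1-2\varepsilon)h$ for all small $t_0$. Apply Lemma 4.2 from time $t_0$, and let $t_0\to0$ and $\varepsilon\to0$. This gives
$$\omega(t)\ge(1-(n+1)Kt)h\quad\text{on }(0,T^*).$$

If $T^*<T$, then $\omega(t')\ge ch$ for a fixed $c>0$ and all $t'<T^*$. Proposition 7.1, with reference metric $c\,h_{1/2}$, gives a flow from $\omega(t')$ for a time independent of $t'$. By Theorem B it agrees with $\omega$ on the overlap. For $t'$ near $T^*$ this contradicts the definition of $T^*$. Hence $T^*=T$.

**A local estimate, and part (3).** Suppose that on a ball $B_r$ we have $a\beta\le\omega_0\le\Lambda\beta$, and $\omega(t)\ge a\beta$ for $t\le T'$. Let $u$ be as in Lemma 3.2, and let $u_0^\varepsilon\ge u_0$ be the mollifications of $u_0$. Then $u_0^\varepsilon+nt\log\Lambda$ is a supersolution on a slightly smaller ball.

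Lemma 4.1(1) and $\varepsilon\to0$ give $u\le u_0+Ct$ on $B_{r/2}$. By (2.2), $\dot u\le C+n$ there. Hence
$$a\beta\le\omega(t)\le C\beta,\qquad|u(t)-u_0|\le Ct\qquad\text{on }B_{r/2}\times(0,T'],\tag{8.1}$$
where $C=C(n,a,\Lambda,r,T')$.

If $\omega_0\le\Lambda h$, then (8.1) holds uniformly in the charts of $h_{1/2}$. Part (3) follows from (F5), applied at a scale comparable to $\sqrt t$.

**Part (2).** Suppose $\omega_0$ is continuous near $z_*$, and let $(z_i,t_i)\to(z_*,0)$ with $t_i>0$. The functions
$$u_i(z,t)=t_i^{-1}\,u\big(z_i+\sqrt{t_i}\,z,\ t_it\big)$$
solve (2.1). By (8.1) and (F5), a subsequence of $dd^cu_i$ converges smoothly to a flow on $\mathbb C^n\times(0,\infty)$ that is uniformly equivalent to $\beta$.

We have $|u_i(t)-u_i(0)|\le Ct$, and $dd^cu_i(0)$ converges locally uniformly to the constant form $\omega_0(z_*)$. So the limit flow starts from this constant form. By Theorem B it is stationary. Evaluating at $(0,1)$ gives $\omega(z_i,t_i)\to\omega_0(z_*)$ along the subsequence. Since the sequence was arbitrary, $\omega$ is continuous up to $t=0$.

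Now suppose $\omega_0$ is smooth near $z_*$. By (8.1), $u\in W^{2,1}_p$ locally up to $t=0$ for every $p<\infty$, and $Du$ is locally bounded. The spatial difference quotients of $u$ solve linear uniformly parabolic equations. Their coefficients are equicontinuous up to $t=0$ by the previous paragraph, and their initial values are uniformly smooth.

The local $W^{2,1}_p$ estimates give $Du\in W_p^{2,1}$. So $D^2u$ is Hölder continuous up to $t=0$, and Schauder estimates give smoothness up to $t=0$. This proves Theorem A. ∎

**Proof of Corollary C.** Put $\kappa'=\frac{n+1}{2n}\kappa$. By Theorem A, a flow $\omega_i$ starts from $\omega_0+h/i$. The second part of Lemma 4.2, applied from times $t_0\to0$, gives
$$\omega_i(t)\ge\Big(\frac1{ni}+\kappa't\Big)h.$$
This bound does not degenerate, so the continuation argument in part (1) extends $\omega_i$ to $(0,\infty)$.

Take a countable cover by relatively compact coordinate balls. On each ball, let $u_0$ be a potential of $\omega_0$ and $u_h$ a bounded potential of $h$. Lemma 3.2 gives potentials $u_i$ of $\omega_i$ with initial value $u_0+u_h/i$.

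Choose $t_i\to0$ so that $u_i(t_i)\to u_0$ in $L^1_{\rm loc}$ on every ball. Since $\dot u_i\ge n\log t-C$, we also have $u_i(t_i)\ge u_0-C$. Thus Lemma 4.3 applies to $u_i(t_i+\cdot)$ on every bounded time interval. A diagonal limit is a flow on $(0,\infty)$ that starts from $\omega_0$ and satisfies $\omega(t)\ge\kappa'th$. It is complete, and it is unique by Theorem B. ∎

## References

[Ca] H.-D. Cao, *Deformation of Kähler metrics to Kähler–Einstein metrics on compact Kähler manifolds*, Invent. Math. 81 (1985).

[Ch] B.-L. Chen, *Strong uniqueness of the Ricci flow*, J. Differential Geom. 82 (2009).

[CKNS] L. Caffarelli, J. Kohn, L. Nirenberg, J. Spruck, *The Dirichlet problem for nonlinear second-order elliptic equations II*, Comm. Pure Appl. Math. 38 (1985).

[CL] A. Chau, M.-C. Lee, *The Kähler Ricci flow around complete bounded curvature Kähler metrics*, arXiv:1904.02233.

[CLT] A. Chau, K.-F. Li, L.-F. Tam, *Deforming complete Hermitian metrics with unbounded curvature*, arXiv:1402.6722.

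[CP] U. Cegrell, L. Persson, *The Dirichlet problem for the complex Monge–Ampère operator: stability in $L^2$*, Michigan Math. J. 39 (1992).

[CZ] B.-L. Chen, X.-P. Zhu, *Uniqueness of the Ricci flow on complete noncompact manifolds*, J. Differential Geom. 74 (2006).

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.

[DL] E. Di Nezza, C. H. Lu, *Uniqueness and short time regularity of the weak Kähler–Ricci flow*, arXiv:1411.7958.

[GLS] H. Ge, A. Lin, L. Shen, *The Kähler–Ricci flow on pseudoconvex domains*, Math. Res. Lett. 26 (2019).

[GT] G. Giesen, P. Topping, *Existence of Ricci flows of incomplete surfaces*, arXiv:1007.3146.

[GZ] V. Guedj, A. Zeriahi, *Regularizing properties of the twisted Kähler–Ricci flow*, arXiv:1306.4089.

[HLT] S. Huang, M.-C. Lee, L.-F. Tam, *Instantaneously complete Chern–Ricci flow and Kähler–Einstein metrics*, arXiv:1902.04017.

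[HP1] S. Huang, Z. Peng, *Strong uniqueness for instantaneously complete Chern–Ricci flow*, arXiv:2610.08233.

[HP2] S. Huang, Z. Peng, *Pseudolocality and strong uniqueness for complete Ricci flows*, arXiv:2610.18364.

[Le] M.-C. Lee, *Uniqueness of Ricci flow with scaling invariant estimates*, preprint (2025).

[Pe] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[Ro] H. Royden, *The Ahlfors–Schwarz lemma in several complex variables*, Comment. Math. Helv. 55 (1980).

[Sh] W.-X. Shi, *Ricci flow and the uniformization on complete noncompact Kähler manifolds*, J. Differential Geom. 45 (1997).

[Sk] H. Skoda, *Sous-ensembles analytiques d'ordre fini ou infini dans $\mathbb C^n$*, Bull. Soc. Math. France 100 (1972).

[ST] J. Song, G. Tian, *The Kähler–Ricci flow on surfaces of positive Kodaira dimension*, Invent. Math. 170 (2007).

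[SW] M. Sherman, B. Weinkove, *Interior derivative estimates for the Kähler–Ricci flow*, Pacific J. Math. 257 (2012).

[To] P. Topping, *Uniqueness of instantaneously complete Ricci flows*, arXiv:1305.1905.

[ToY] P. Topping, H. Yin, *Smoothing a measure on a Riemann surface using Ricci flow* (2021), and *Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces*, Proc. London Math. Soc. (2024).

[TY] G. Tian, S.-T. Yau, *Complete Kähler manifolds with zero Ricci curvature I*, J. Amer. Math. Soc. 3 (1990).

[TZ] G. Tian, Z. Zhang, *On the Kähler–Ricci flow on projective manifolds of general type*, Chinese Ann. Math. Ser. B 27 (2006).

[Wa] L. Wang, *On the regularity theory of fully nonlinear parabolic equations II*, Comm. Pure Appl. Math. 45 (1992).
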